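\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=.9in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\let\Om=\Omega
\let\pa=\partial
\def\dive{\mathop{\rm div}\nolimits}
\def\dist{\mathop{\rm dist}\nolimits}
\def\cof{\mathop{\rm cof}\nolimits}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Large solutions with surface tension]{Regularity of large solutions to the free boundary problem in 2-D Navier--Stokes flow with surface tension}
\author{Claude}
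\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a two-dimensional viscous incompressible fluid bounded by a free surface that carries surface tension. We prove that a strong solution of the Navier--Stokes equations, of any size, cannot become singular while the arc-chord constant of the surface stays bounded. Nothing is assumed about the curvature or the velocity. We apply this to a fluid in a vessel with free-slip walls and contact points that move at a right angle: if the slope stays bounded and the depth stays bounded below, then no singularity forms, and global solutions relax to the flat state. The proof combines a Saint-Venant estimate with exponent above $1/2$, weighted bounds for the Stokes semigroup in rough domains, a blow-up argument, and a Liouville theorem for ancient capillary Stokes flows.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Formulation of the problem}

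Let $\mathbb{M}$ be the plane or a flat cylinder $(\R/2W\mathbb{Z})\times\R$. The cylinder will allow us to treat a vessel by reflection. At time $t$ the fluid fills a bounded connected open set $\Om(t)\subset\mathbb{M}$. Its boundary $\Sigma(t)$ is a finite union of disjoint simple closed curves, with the fluid on one side of each. We write $\nu$ for the outward normal, $\tau$ for the unit tangent, and $\pa_\Sigma$ for the derivative in arclength. The velocity and the pressure obey
\begin{equation}\label{eq:ns}
\left\{
\begin{aligned}
&\pa_tu+u\cdot\nabla u=\dive S(u,p)+f,\qquad \dive u=0 &&\text{in }\Om(t),\\
&S(u,p)\nu=\sigma\,\pa_\Sigma\tau &&\text{on }\Sigma(t),\\
&\text{the normal velocity of }\Sigma(t)\text{ equals }u\cdot\nu.
\end{aligned}
\right.
\end{equation}
Here $S(u,p)=2\mu\D u-pI$ with $\D u=\frac12(\nabla u+\nabla u^\top)$, the force $f$ is bounded and measurable, and $\mu,\sigma>0$. After rescaling space and time we have $2\mu=\sigma=1$.

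\begin{definition}
Fix $4<q<\infty$. A solution is strong on $[0,T]$ if $u,\nabla u,\nabla^2u,\pa_tu,p,\nabla p$ are in $L^q$ of the space-time fluid region and if, locally in space and in $t\in[0,T]$, the fluid lies on one side of the graph of a function
\[
h\in L^q_tW^{3-1/q,q}_x\cap W^{1,q}_tW^{2-1/q,q}_x.
\]
It is strong on $[0,T)$ if it is strong on $[0,T']$ for every $T'<T$.
\end{definition}

This is the maximal regularity class of the local existence theory \cite{Sh}. In it, $\nabla u$ and the curvature are continuous. For test fields with $\dive\psi=0$ we have
\begin{equation}\label{eq:weak}
\frac{d}{dt}\int_{\Om(t)}u\cdot\psi=\int_{\Om(t)}\big(u\cdot\pa_t\psi+u\otimes u:\nabla\psi-\D u:\D\psi+f\cdot\psi\big)-\int_{\Sigma(t)}\tau\cdot\pa_\Sigma\psi.
\end{equation}
The area $|\Om(t)|$ is constant, and
\begin{equation}\label{eq:energy}
\frac{d}{dt}\Big(\frac12\int_{\Om(t)}|u|^2+|\Sigma(t)|\Big)+\int_{\Om(t)}|\D u|^2=\int_{\Om(t)}f\cdot u.
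\end{equation}

\subsection{Small and large solutions}

In a fixed smooth planar domain, solutions of the Navier--Stokes equations stay regular whatever their size. With a free surface, regularity is known for short times and near equilibrium; see Beale \cite{Be}, Solonnikov \cite{So}, and the survey in \cite{Sh}. The theory of contact lines is perturbative as well. Schweizer \cite{Sc} treated the right angle. For dynamic angles, Zheng and Tice \cite{ZT} constructed local Stokes flows near equilibrium, and Guo and Tice \cite{GT} proved their decay. Inertia, three dimensions and small angles are studied in \cite{GTWYZ}, \cite{GTY} and \cite{GKLMS}, respectively.

Large solutions can break down, because the surface can run into itself. Such splash singularities were constructed in \cite{CCFGG,CS} for $\sigma=0$, and by Giga and Gu \cite{GG} for $\sigma>0$. The regularity problem for \eqref{eq:ns} is therefore to decide whether anything goes wrong while the surface stays away from self-intersection. For instance, the curvature might blow up at a corner or a spiral, or the velocity might concentrate at the surface. The identity \eqref{eq:energy} controls only the length of $\Sigma(t)$, whereas scaling calls for control of its tangent. The continuation criteria that we know for related capillary problems, such as \cite{KPW} for two viscous fluids and \cite{HLY} for the Euler equations, require bounds on the curvature and on derivatives of the velocity, in addition to the absence of self-intersection.

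We measure the distance from self-intersection by the arc-chord constant
\begin{equation}\label{eq:K}
\cK(\Om)=\sup_{x\ne y\in\Sigma}\frac{\min\{1,d_\Sigma(x,y)\}}{|x-y|}+\max_i\frac1{|\Sigma_i|}.
\end{equation}
Here the $\Sigma_i$ are the components of $\Sigma$, and $d_\Sigma$ is the distance along $\Sigma$, which is infinite between different components. The last term detects a bubble shrinking to a point. For a simply connected drop it is controlled by the area.

\subsection{Main theorems}

\begin{theorem}\label{thm:main}
Let $T<\infty$, and let $(u,p,\Om)$ be a solution of \eqref{eq:ns} that is strong on $[0,T)$. If
\[
\sup_{0\le t<T}\cK(\Om(t))<\infty,
\]
then the solution is strong on $[0,T]$. In particular, the curvature of $\Sigma(t)$ and the Lipschitz norm of $u(t)$ remain bounded up to time $T$.
\end{theorem}

The condition is clearly necessary, and by \cite{GG} it can fail. When it holds, the state at time $T$ has the regularity $W^{2-2/q,q}\times W^{3-2/q,q}$ of initial data for the strong class. Thus Theorem \ref{thm:main} is the continuation criterion that accompanies the local theory.

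Next consider the vessel $(0,W)\times(0,\infty)$ under gravity $f=-ge_2$, $g\ge0$, with the fluid in $\{0<x_2<\zeta(x_1,t)\}$. We impose \eqref{eq:ns} in the fluid and on the graph of $\zeta$, together with
\begin{equation}\label{eq:walls}
u\cdot\nu=0,\quad \D u\,\nu\cdot\tau=0\quad\text{on the wetted walls},\qquad \pa_1\zeta(0,t)=\pa_1\zeta(W,t)=0.
\end{equation}
The contact points are free to move. Strong solutions are defined by the same integrability as before.

\begin{theorem}\label{thm:vessel}
Let $0<T\le\infty$. Suppose that a solution in the vessel is strong on $[0,T)$ and that $|\pa_1\zeta|+1/\zeta$ is bounded on $[0,W]\times[0,T)$. If $T<\infty$, then the solution is strong on $[0,T]$. If $T=\infty$, then as $t\to\infty$ the velocity tends to zero uniformly and $\zeta(\cdot,t)$ tends to its mean value in $C^1$.
\end{theorem}

\begin{remark}
Neither theorem has a smallness assumption. We do not determine which of the ways in which $\cK$ might blow up can actually occur. Also, \eqref{eq:walls} is the frictionless, neutrally wetting limit of the wall conditions in \cite{GT,ZT}. Our method does not cover their general dynamic contact angle.
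\end{remark}

We now outline the proof and indicate where its ingredients come from.

\textbf{Linear estimates in rough domains}. Near a traction-free arc-chord boundary, a Stokes flow is H\"older continuous with an exponent $\lambda>1/2$. This is a Saint-Venant estimate for the Airy stress function, of the type found by Kondratiev, Oleinik and their collaborators \cite{KO}. We prove it, and then show that the Stokes semigroup decays in space with the same exponent. The strict inequality $\lambda>1/2$ makes the effect of a force spread along a curve summable.

\textbf{The surface controls the velocity}. For $1/2<\alpha<\lambda$ we bound the $C^\alpha$ norm of $u$ linearly by the $C^\alpha$ norm of $\tau$. To do so we test \eqref{eq:weak} with the Stokes semigroup of the domain frozen at the final time. This avoids both the pressure and any time derivative of the geometry. The result, Theorem \ref{thm:velocity}, is where inertia is controlled.

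\textbf{Blow-up}. If the $C^\alpha$ norm of $\tau$ were unbounded, we would dilate space and time by the same factor, at the scale where the norm is attained, as in Simon's proof of the Schauder estimates \cite{Si}. By the previous step inertia disappears in the limit. We would obtain an ancient Stokes flow whose surface is not flat.

\textbf{A Liouville theorem}. Theorem \ref{thm:liouville} says that no such flow exists. In planar Stokes flow the surface outruns a holomorphic vector field at a constant normal speed. This structure underlies the exact solutions and conserved moments of Hopper \cite{Ho}, Richardson \cite{Ri}, and Cummings, Howison and King \cite{CHK}. We bound the holomorphic field by means of Miranda's subharmonic function \cite{Mi}, and use a quantitative Schwarz lemma to show that its flow sweeps the distant past out to infinity. The fluid region is then a null quadrature domain in the sense of Sakai \cite{Sa}, and hence a half-plane.

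\subsection{Notation}

We write $a\lesssim b$ for $a\le Cb$. In Sections 2 and 3 the constants depend only on $\mathbb{M}$, on the exponents, and on the number $K$ introduced below. Afterwards they may also depend on the solution under study, but never on time. We set $d=\dist(\cdot,\Sigma)$. When a point $x_0\in\Sigma$ is fixed we take it as the origin and write $B_r=B_r(x_0)$ and $\Om_r=\Om\cap B_r$. The symbol $\|\cdot\|_O$ denotes the norm of $L^2(O)$, and $\|\cdot\|$ that of $L^2(\Om)$. Finally,
\[
[\tau]_\alpha=\sup_{x\neq y}\frac{|\tau(x)-\tau(y)|}{d_\Sigma(x,y)^\alpha},\qquad
\langle u\rangle_\alpha=\sup_{x\in\mathbb{M},\,r>0}r^{-\alpha}\|\nabla u\|_{\Om\cap B_r(x)}.
\]

\subsection{Plan of the paper}

Section 2 collects facts about arc-chord domains. Section 3 treats the linear Stokes problem in a fixed domain, and Section 4 estimates the velocity. Section 5 contains the Liouville theorems. The main theorems are proved in Section 6.

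\section{Functional setting and basic estimates}

\subsection{Arc-chord domains}

Fix $K\ge1$. We use two kinds of $C^1$ domains, and no estimate depends on their $C^1$ character. A \emph{bounded $K$-domain} is a domain as in Section 1 with $\cK(\Om)+|\Sigma|+|\Om|\le K$. An \emph{unbounded $K$-domain} is one side of a curve through infinity in $\R^2$ on which $d_\Sigma(x,y)\le K|x-y|$.

\begin{lemma}\label{lem:geom}
There are $r_0,c,C>0$ such that the following hold for a bounded $K$-domain, $x_0\in\Sigma$, and $0<r\le r_0$.
\begin{enumerate}[(1)]
\item The circle $\pa B_r$ contains an arc of angle $c$ outside $\overline\Om$. Both $\Om_r$ and $B_r\setminus\overline\Om$ contain discs of radius $cr$. The set $B_{cr}\setminus\overline\Om$ lies in one component of $B_r\setminus\overline\Om$.
\item For any $R\ge r$, the set $\Sigma\cap B_R$ is covered by $CR/r$ discs of radius $r$.
\item There is a domain between $\Om_r$ and $\Om_{Cr}$ on which the inequalities of Poincar\'e and Korn hold with scale-invariant constants.
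\item Hardy's inequality $\|v/d\|\lesssim\|\nabla v\|$ holds for $v\in H^1_0(\Om)$. For $0<\rho\le r$ and $1/2<\alpha<1$,
\begin{align}
\int_{\Sigma\cap B_r}|\psi|+\frac1\rho\int_{B_r\cap\{d<\rho\}}|\psi|&\lesssim r\|\nabla\psi\|_{B_{Cr}}+\|\psi\|_{B_{Cr}},&&\psi\in H^1(B_{Cr}),\label{eq:trace}\\
\Big|\int_\Sigma\tau\cdot\pa_\Sigma\psi\Big|&\lesssim[\tau]_\alpha r^\alpha\|\nabla\psi\|_{B_r},&&\psi\in H^1_0(B_r).\label{eq:tension}
\end{align}
\item A linear operator $E$ extends each divergence-free $v\in H^1(\Om)$ to a divergence-free $H^1$ field on the $r_0$-neighborhood of $\Om$, with
\[
\|Ev\|_{B_r}\lesssim\|v\|_{\Om_{Cr}},\qquad\|\nabla Ev\|_{B_r}\lesssim\|\nabla v\|_{\Om_{Cr}},\qquad\|Ev\|_{L^\infty}\lesssim\|v\|_{L^\infty}.
\]
\end{enumerate}
An unbounded $K$-domain is the image of a half-plane under a $C$-bi-Lipschitz map of $\R^2$, and satisfies (1)--(3) and \eqref{eq:tension} for all $r$.
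\end{lemma}

\begin{proof}
Lift $\Sigma$ to the plane if $\mathbb{M}$ is a cylinder. Its components are chord-arc curves with controlled constants, whose diameters and mutual distances are bounded below. A chord-arc curve is the image of a circle or a line under a bi-Lipschitz map of the plane with controlled constant \cite[Chapter 7]{Po}. So near $x_0$ the domain is a bi-Lipschitz image of a half-plane. This gives (1)--(4). For the arc in (1), note that the image of the exterior normal ray crosses $\pa B_r$ at distance $\gtrsim r$ from $\Sigma$. For (3), take the image of a half-disc. It is a John domain, so Korn's inequality holds there \cite{ADM}. For \eqref{eq:tension}, the trace of $\psi$ lies in $H^{1/2}$ of an arc of length $Cr$, and $C^\alpha\subset H^{1/2}$ on that arc.

For (5), apply the $H^2$ extension of Jones \cite{Jo} to a stream function of $v$. To each small Whitney square of the exterior one attaches a nearby Whitney square of $\Om$ of comparable size, and the affine function with the same mean and mean gradient as the stream function there. These functions are glued by a partition of unity. The construction commutes with the addition of constants, so $Ev$ is well defined even if the stream function is multivalued. The squares attached to neighbors are joined by Whitney chains of bounded length, and Poincar\'e's inequality on these chains gives the three bounds.
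\end{proof}

By (3) and Morrey's lemma, $|u(x)-u(y)|\lesssim\langle u\rangle_\alpha|x-y|^\alpha$ in any $K$-domain. In a bounded one it follows that
\begin{equation}\label{eq:sup}
\|u\|_{L^\infty}\lesssim r^{-1}\|u\|+r^\alpha\langle u\rangle_\alpha\qquad(0<r\le r_0).
\end{equation}

\subsection{The Stokes operator and the pressure}

Let $\Om$ be a bounded $K$-domain. Let $V=\{v\in H^1(\Om):\dive v=0\}$, and let $H$ be its closure in $L^2$. The form $\int_\Om\D v:\D\psi$ on $V$ defines a nonnegative self-adjoint operator $\cA$ on $H$. Its resolvent and its semigroup act on $V^*$ by duality.

Suppose that $v\in V$ satisfies $\int\D v:\D\psi=\int(F:\nabla\psi+F_0\cdot\psi)$ for all $\psi\in V$. Since $\dive:H^1(\Om)\to L^2(\Om)$ is onto, there is $p\in L^2(\Om)$ such that the identity holds for all $\psi\in H^1(\Om)$ with $S(v,p)$ in place of $\D v$. We claim that
\begin{equation}\label{eq:pressure}
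\|p\|_{\Om_r}\lesssim\|\D v\|_{\Om_r}+\|F\|_{\Om_r}+r\|F_0\|_{\Om_r}\qquad(r\le r_0).
\end{equation}
Indeed, extend $p|_{\Om_r}$ to a function of mean zero on $B_r$ by placing a constant on an exterior disc. Solving the divergence equation on $B_r$ gives $\psi\in H^1_0(B_r)$ with $\dive\psi=p$ in $\Om_r$ and $\|\nabla\psi\|_{B_r}\lesssim\|p\|_{\Om_r}$. Testing with $\psi$ yields \eqref{eq:pressure}.

We also recall that a symmetric, divergence-free matrix of distributions on a disc or on $\R^2$ equals $-\cof\nabla^2A$ for a scalar $A$, the Airy function. It is unique up to affine functions.

\section{Linear problem}

\subsection{Stationary estimates}

\begin{lemma}\label{lem:airy}
There is $\lambda_1\in(1/2,1)$ with the following property. Let $\Om$ be a $K$-domain and $x_0\in\Sigma$, and assume $R\le r_0$ if $\Om$ is bounded. If $A\in H^2(B_R)$ is biharmonic in $\Om_R$ and vanishes outside $\Om$, then
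\[
\|\nabla^2A\|_{B_r}\lesssim(r/R)^{\lambda_1}\|\nabla^2A\|_{B_R}\qquad(0<r\le R).
\]
\end{lemma}

\begin{proof}
Rescale so that $R=1$, and put $|Z|_\beta^2=\sum_{j=0}^2\int|x|^{2j-4-2\beta}|\nabla^jZ|^2$.

Step 1 -- Coercivity.

We claim that for $0\le\beta\le1/2$ and $Z\in C_c^\infty(\Om_1)$,
\begin{equation}\label{eq:coercive}
\int\Delta Z\,\Delta(|x|^{-2\beta}Z)\gtrsim|Z|_\beta^2.
\end{equation}
Write $x=e^{t+i\theta}$ and $Z=e^{(1+\beta)t}y(t,\theta)$. Then $|Z|_\beta$ is comparable to $\|y\|_{H^2(dt\,d\theta)}$, and the left side equals
\[
\iint\big(y_{tt}^2+2y_{t\theta}^2+(2-6\beta^2)y_t^2\big)+\int Q_\beta(y(t,\cdot))\,dt,
\]
where
\[
Q_\beta(y)=\int\big(y_{\theta\theta}^2-2(1+\beta^2)y_\theta^2+(1-\beta^2)^2y^2\big)\,d\theta.
\]
For each $t$, the function $y(t,\cdot)$ vanishes on an arc of length $c$. Cut the circle inside this arc and expand $y$ in the functions $e^{ik\theta}$ with $k\in\mathbb{Z}+\frac12$. The symbol of $Q_\beta$ is
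\[
\big((k-1)^2-\beta^2\big)\big((k+1)^2-\beta^2\big).
\]
It is nonnegative, and it vanishes only if $\beta=1/2$ and $|k|\le3/2$. A nonzero trigonometric polynomial cannot vanish on an arc, so $Q_\beta(y)>0$ unless $y=0$. Since $Q_\beta$ is a compact perturbation of the squared $H^2$ norm, we get $Q_\beta(y)\gtrsim\|y\|_{H^2}^2$ uniformly in $\beta$. This proves \eqref{eq:coercive}.

Step 2 -- Raising the weight.

Let $\chi\in C_c^\infty(B_1)$ equal $1$ on $B_{1/2}$. Poincar\'e's inequality on circles gives $\|A\|_{H^2(B_1)}+|\chi A|_0\lesssim\|\nabla^2A\|_{B_1}$. Suppose that $|\chi A|_\beta<\infty$ for some $\beta\in[0,1/2]$. Put $m=(|x|^2+\epsilon^2)^{-\delta/2}$ and $Z=m\chi A$. By cutting off near the origin and approximating, we may use $Z$ in \eqref{eq:coercive}, and we may test $\Delta^2A=0$ with $|x|^{-2\beta}m\chi Z$. As $|\nabla^jm|\lesssim\delta|x|^{-j}m$ for $j=1,2$, we find
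\[
0=\int\Delta A\,\Delta(|x|^{-2\beta}m\chi Z)=\int\Delta Z\,\Delta(|x|^{-2\beta}Z)+O(\delta|Z|_\beta^2)+O(\|A\|_{H^2(B_1)}^2).
\]
For $\delta\le\delta_0(K)$ we absorb the middle term and let $\epsilon\to0$. This gives $|\chi A|_{\beta+\delta}\lesssim\|\nabla^2A\|_{B_1}$. Finitely many steps lead from $\beta=0$ to $\beta=1/2$, and one more leads to $\lambda_1=1/2+\delta_0$.
\end{proof}

With $c$ as in Lemma \ref{lem:geom}(1), we fix for the rest of the paper exponents such that
\begin{equation}\label{eq:exponents}
1/2<\alpha<\lambda<\lambda_1,\qquad\lambda(2-c/\pi)<1.
\end{equation}
In the remainder of this section $\Om$ is a bounded $K$-domain, $x_0\in\Sigma$, and $r_1$ is a small fixed multiple of $r_0$.

\begin{lemma}\label{lem:decay}
For $v\in D(\cA)$ and $r\le R\le r_1$,
\[
\|\D v\|_{\Om_r}\lesssim(r/R)^\lambda\big(\|\D v\|_{\Om_R}+R\|\cA v\|_{\Om_R}\big).
\]
\end{lemma}

\begin{proof}
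For $\rho\le R$ let $V_\rho$ consist of the elements of $V$ that vanish outside $B_\rho$. On $V_\rho$ we have $\|\psi\|\lesssim\rho\|\nabla\psi\|\lesssim\rho\|\D\psi\|$, by Lemma \ref{lem:geom}(1) and (3). Let $v_2\in V_\rho$ solve $\int\D v_2:\D\psi=\int\cA v\cdot\psi$ for $\psi\in V_\rho$. Then $\|\D v_2\|\lesssim\rho\|\cA v\|_{\Om_R}$.

The field $v_1=v-v_2$ satisfies $\int\D v_1:\D\psi=0$ on $V_\rho$. The argument for \eqref{eq:pressure} yields $p_1$ with $\|p_1\|_{\Om_\rho}\lesssim\|\D v_1\|_{\Om_\rho}$ such that $\one_\Om S(v_1,p_1)$ is divergence-free in all of $B_\rho$. Its Airy function $A$ is affine on each component of $B_\rho\setminus\overline\Om$, so we may assume that $A=0$ on $B_{c\rho}\setminus\Om$. In $\Om_\rho$ the function $\Delta A=2p_1$ is harmonic. Lemma \ref{lem:airy} now gives
\[
\|\D v\|_{\Om_r}\lesssim(r/\rho)^{\lambda_1}\|\D v\|_{\Om_\rho}+\rho\|\cA v\|_{\Om_R}\qquad(r\le\rho\le R).
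\]
We conclude by Campanato's iteration lemma \cite[Chapter III]{Gi}.
\end{proof}

\subsection{Weighted estimates for the semigroup}

For $0<\ell\le\rho$ we set
\[
m_\rho=(1+|x|/\rho)^\lambda,\qquad\|\varphi\|_{\rho,\ell}=\|m_\rho\nabla\varphi\|+\ell^{-1}\|m_\rho\varphi\|.
\]
We call $\mathcal{F}\in V^*$ a \emph{$(\rho,\ell)$-source} if $\mathcal{F}(\psi)=\int_{\Om_\rho}(F:\nabla\psi+F_0\cdot\psi)$ with $\|F\|+\ell\|F_0\|\le1$.

\begin{lemma}\label{lem:resolvent}
Let $|\arg z|\le3\pi/4$ and $\ell=|z|^{-1/2}\le\min\{\rho,r_1\}$. If $\mathcal{F}$ is a $(\rho,\ell)$-source, then $\varphi=(z+\cA)^{-1}\mathcal{F}$ satisfies $\|\varphi\|_{\rho,\ell}\lesssim1$.
\end{lemma}

\begin{proof}
Testing with $\bar\varphi$ gives $\|\nabla\varphi\|+\ell^{-1}\|\varphi\|\lesssim1$. Let $L$ be a large constant. The diameter of $\Om$ is bounded in terms of $K$, so we may assume that $L\rho<r_0$. Put
\[
m=\Big(\frac{\min\{\max\{|x|,L\rho\},r_0\}}{L\rho}\Big)^\lambda,\qquad\cN=\|m\D\varphi\|+\ell^{-1}\|m\varphi\|.
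\]
Introduce the pressure $p$ and test with $m^2\bar\varphi$. Since $|\nabla m|\le m/(L\rho)$,
\begin{equation}\label{eq:res1}
\cN^2\lesssim1+L^{-1}\cN^2+\ell\cN\|p\nabla m\|,
\end{equation}
with a constant independent of $L$. We apply \eqref{eq:pressure} on discs of radius $4\ell$ centered on $\Sigma$, and on $B_{2\rho}$, to obtain
\begin{equation}\label{eq:res2}
\|mp\|_{\Om\cap\{d<2\ell\}}+(\ell/\rho)\|p\|_{\Om_{2\rho}}\lesssim1+\cN.
\end{equation}

Elsewhere we use that $p$ is harmonic in $\Om\setminus\overline{B_\rho}$. Let $\chi$ be a smooth function that vanishes on $[0,3/2]$ and equals $1$ on $[2,\infty)$. For a small $\delta>0$ set
\[
\xi=m\,\big(d/(L\rho)\big)^\delta\chi(d/\ell)\chi(|x|/\rho).
\]
Harmonicity gives $\|\nabla(p\xi)\|=\|p\nabla\xi\|$. By \eqref{eq:res2}, therefore,
\[
\|\nabla(p\xi)\|\le\lambda\big\|p\xi/|x|\big\|_{\Om_{r_0}}+\delta\|p\xi/d\|+CL^{-\delta}\ell^{-1}(1+\cN).
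\]
On each circle $|x|=r\le r_0$, the function $p\xi$ is supported in an arc of angle $2\pi-c$. Wirtinger's inequality bounds the first term on the right by $\lambda(2-c/\pi)\|\nabla(p\xi)\|$. In view of \eqref{eq:exponents} and Hardy's inequality, the first two terms can be absorbed if $\delta$ is small. Hence $\ell\|p\xi/d\|\lesssim L^{-\delta}(1+\cN)$.

On the support of $\nabla m$ we have $|x|\ge\max\{d,L\rho\}$. So $|\nabla m|\le\xi/d$ wherever $d\ge2\ell$. Using \eqref{eq:res2} where $d<2\ell$, we get $\ell\|p\nabla m\|\lesssim L^{-\delta}(1+\cN)$. For large $L$, \eqref{eq:res1} now gives $\cN\lesssim1$. Finally, $m$ is comparable to $m_\rho$, and Korn's inequality on discs of radius comparable to $\ell$ replaces $\D\varphi$ by $\nabla\varphi$.
\end{proof}

\begin{proposition}\label{prop:semigroup}
Let $r>0$ and $\mathcal{F}(\psi)=\int_{\Om_r}F:\D\psi$ with $\|F\|\le1$. For $0<s\le r_1^2$ put $\ell=\sqrt s$ and $\rho=\max\{r,\ell\}$. Then $\varphi(s)=e^{-s\cA}\mathcal{F}$ satisfies
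\[
\|\varphi(s)\|_{\rho,\ell}+s\|\pa_s\varphi(s)\|_{\rho,\ell}\lesssim s^{-1}(r/\rho)^\lambda.
\]
\end{proposition}

\begin{proof}
Write $e^{-s\cA}$ as the integral of $(2\pi i)^{-1}e^{sz}(z+\cA)^{-1}$ over the boundary of $\{|z|>1/s,\ |\arg z|<3\pi/4\}$. On this contour $|z|^{-1/2}\le\ell$. Thus Lemma \ref{lem:resolvent} gives, for every $(\rho,\ell)$-source $\mathcal{G}$,
\begin{equation}\label{eq:semi}
\|\cA^je^{-s\cA}\mathcal{G}\|_{\rho,\ell}\lesssim s^{-1-j},\qquad j=0,1,2.
\end{equation}
This settles the case $r\ge\ell$. If $r<\ell$, then Lemma \ref{lem:decay} with $R=\ell$ and the Hahn--Banach theorem provide $(\ell,\ell)$-sources $\mathcal{G}_1\in V^*$ and $\mathcal{G}_2\in H$ such that
\[
\mathcal{F}(v)=C(r/\ell)^\lambda\big(\mathcal{G}_1(v)+s\,\mathcal{G}_2(\cA v)\big)\qquad\text{for }v\in D(\cA).
\]
Hence $\varphi(s)=C(r/\ell)^\lambda(e^{-s\cA}\mathcal{G}_1+s\cA e^{-s\cA}\mathcal{G}_2)$. We apply \eqref{eq:semi} to this expression and to $\pa_s\varphi=-\cA\varphi$.
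\end{proof}

\section{Estimate of the velocity}

In this section $0<T\le\infty$, the solution is strong on $[0,T)$, and
\begin{equation}\label{eq:hyp}
\sup_{0\le t<T}\big(\cK(\Om(t))+|\Sigma(t)|+|\Om(t)|+\|u(t)\|\big)+\int_0^T\|\D u\|^2\,dt\le K.
\end{equation}
By \eqref{eq:energy}, this holds for some $K$ under the hypotheses of Theorem \ref{thm:main}. The quantities
\[
M(t)=\sup_{t'\le t}[\tau(t')]_\alpha,\qquad N(t)=\sup_{t'\le t}\langle u(t')\rangle_\alpha
\]
are finite for $t<T$. We set $t_*=\min\{1,T/2\}$.

\begin{theorem}\label{thm:velocity}
Assume \eqref{eq:hyp}. Then $N(t)\lesssim1+M(t)$ for $0\le t<T$.
\end{theorem}

\begin{proof}
Step 1 -- The scales.

Fix $t_1<T$ and write $M=M(t_1)$, $N=N(t_1)$. We may assume that $N$ is large. By \eqref{eq:sup}, on $[0,t_1]$ we have
\begin{equation}\label{eq:U}
|u|\le U:=CN^{1/(1+\alpha)}.
\end{equation}
For $\kappa\in(0,1)$ define
\[
\ell_0=\frac\kappa U,\qquad\varepsilon^2=\sup_{t_*\le t<T}\int_{t-\ell_0^2}^t\|u\|_{H^1}^2,\qquad N_1=1+M+(\kappa^b+\varepsilon\kappa^{-1-\alpha})N,
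\]
where $b=\min\{\alpha-\frac12,1-\alpha\}$. For fixed $\kappa$, both $\ell_0$ and $\varepsilon$ tend to zero as $N\to\infty$, by \eqref{eq:hyp} and Korn's inequality. We will prove that $N\lesssim N_1$ with a constant independent of $\kappa$. The theorem follows by choosing first $\kappa$ small and then $N$ large. Since $N(t_*)$ is a constant, it suffices to estimate $\langle u(t)\rangle_\alpha$ for $t_*\le t\le t_1$.

Step 2 -- Duality with the frozen domain.

Write $\Om=\Om(t)$ and fix $x_0\in\Sigma(t)$, $r>0$, and a symmetric $F\in C_c^\infty(\Om_r)$ with $\|F\|\le1$. Let $\varphi(s)$, $\ell=\sqrt s$ and $\rho$ be as in Proposition \ref{prop:semigroup}, and let $\psi=E\varphi$. For $0<s\le\ell_0^2$ write $\Om^s=\Om(t-s)$ and $\Sigma^s=\Sigma(t-s)$. Let $\bar u$ be the extension of $u(t-s)$ from $\Om^s$ given by Lemma \ref{lem:geom}(5). The surface moves with speed at most $U$. So the symmetric difference of $\Om^s$ and $\Om$ lies within distance
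\[
Us\le\kappa\ell
\]
of both $\Sigma^s$ and $\Sigma(t)$. In particular $\bar u|_\Om\in V$, whence $\int_\Om(\bar u\cdot\pa_s\varphi+\D\bar u:\D\varphi)=0$.

Let $I(s)=\int_{\Om^s}\bar u\cdot\psi$. As $s\to0$, $\varphi(s)$ converges in $L^2$ to the projection of $-\dive F$ on $H$, and so $I(s)\to\int F:\D u(t)$. By \eqref{eq:weak} and the last identity,
\begin{equation}\label{eq:dual}
\begin{aligned}
I'(s)={}&\int(\one_{\Om^s}-\one_\Om)\big(\bar u\cdot\pa_s\psi+\D\bar u:\D\psi\big)-\int_{\Sigma^s}(\bar u\cdot\nu)(\bar u\cdot\psi)+\int_{\Sigma^s}\tau\cdot\pa_\Sigma\psi\\
&+\int_{\Om^s}(\bar u\cdot\nabla\bar u-f)\cdot\psi.
\end{aligned}
\end{equation}

Step 3 -- The terms near the surface.

Take a maximal $\ell$-separated set of points $x_j\in\Sigma(t)$. The discs $B^j=B_{4\ell}(x_j)$ carry a partition of unity at scale $\ell$ on the $\ell$-neighborhood of $\Sigma(t)$. Let
\[
a_j=\sum_{i=0}^1s^i\big(\|\nabla\pa_s^i\psi\|_{CB^j}+\ell^{-1}\|\pa_s^i\psi\|_{CB^j}\big).
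\]
We estimate the contribution of $B^j$ to the first line of \eqref{eq:dual}. By \eqref{eq:trace}, the term with $\pa_s\psi$ and the term with $\bar u\cdot\nu$ each contribute at most a multiple of
\[
U^2\ell\,a_j=U^{1+\alpha}\ell^\alpha(U\ell)^{1-\alpha}a_j\lesssim\kappa^bN\ell^\alpha a_j.
\]
Inside $B^j$ the symmetric difference is covered by $C\ell/(Us)$ discs of radius $CUs$ centered on $\Sigma^s$. On each of them the $L^2$ norm of $\nabla\bar u$ is $O(N(Us)^\alpha)$. Thus the viscous term contributes at most a multiple of $N\ell^\alpha(U\ell)^{\alpha-1/2}a_j\le\kappa^bN\ell^\alpha a_j$. By \eqref{eq:tension}, the surface tension term contributes $O(M\ell^\alpha a_j)$.

Because $2\lambda>1$, Lemma \ref{lem:geom}(2) gives $\sum_jm_\rho(x_j)^{-2}\lesssim\rho/\ell$. The Cauchy--Schwarz inequality and Proposition \ref{prop:semigroup} then show that
\begin{equation}\label{eq:sum}
\ell^\alpha\sum_ja_j\lesssim\frac{\ell^\alpha}s\Big(\frac r\rho\Big)^\lambda\Big(\frac\rho\ell\Big)^{1/2}=\frac{r^\alpha}s\min\Big\{\Big(\frac\ell r\Big)^{\alpha-1/2},\Big(\frac r\ell\Big)^{\lambda-\alpha}\Big\}.
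\end{equation}
The integral of the right side over $0<s<\infty$ is $O(r^\alpha)$. Hence the first line of \eqref{eq:dual} has time integral $O(N_1r^\alpha)$.

Step 4 -- The remaining terms.

Summing over dyadic annuli gives $\|m_\rho^{-1}(\bar u\cdot\nabla\bar u-f)\|_{\Om^s}\lesssim(UN+1)\rho^\alpha$. Also $\|m_\rho\psi\|_{\Om^s}\lesssim s^{-1/2}(r/\rho)^\lambda$. The time integral of the second line of \eqref{eq:dual} is therefore at most a multiple of $(UN+1)\ell_0r^\alpha\lesssim N_1r^\alpha$.

Now choose $s\in[\ell_0^2/2,\ell_0^2]$ with $\|u(t-s)\|_{H^1}\lesssim\varepsilon/\ell_0$. Then
\[
I(s)=\int F:\D(e^{-s\cA}\bar u)+\int(\one_{\Om^s}-\one_\Om)\bar u\cdot\psi.
\]
The last term is $O(sU^2\ell\sum a_j)$, which is $O(N_1r^\alpha)$ by \eqref{eq:sum}. For $v=e^{-s\cA}\bar u$ the spectral theorem gives $\|\D v\|+\ell_0\|\cA v\|\lesssim\varepsilon/\ell_0$. By Lemma \ref{lem:decay}, the first term is at most a multiple of
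\[
\min\{1,(r/\ell_0)^\lambda\}\,\varepsilon/\ell_0\le\varepsilon\ell_0^{-1-\alpha}r^\alpha\lesssim N_1r^\alpha.
\]
Integrating \eqref{eq:dual} and taking the supremum over $F$, we conclude that $\|\D u(t)\|_{\Om_r}\lesssim N_1r^\alpha$.

By Korn's inequality there are constant skew matrices $J_r$ with $\|\nabla u-J_r\|_{\Om_r}\lesssim N_1r^\alpha$. Then $|J_r-J_{2r}|\lesssim N_1r^{\alpha-1}$, and $|J_{r_1}|\lesssim N_1$ because $\|u\|\le K$. Since $\alpha<1$, summation gives
\begin{equation}\label{eq:bdry}
\|\nabla u(t)\|_{\Om(t)\cap B_r(x_0)}\lesssim N_1r^\alpha\qquad\text{for all }t\le t_1,\ x_0\in\Sigma(t),\ r>0.
\end{equation}

Step 5 -- Interior discs.

Let $x\in\Om(t)$ and $R=\min\{d(x)/4,\ell_0\}$. As $UR\le1$, the cylinder $Q=B_{2R}(x)\times(t-R^2,t)$ lies in the fluid. The vorticity solves $\pa_t\omega+u\cdot\nabla\omega-\frac12\Delta\omega=\operatorname{curl}f$. Local boundedness for parabolic equations \cite[Chapter III]{LSU} gives
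\[
|\omega(x,t)|\lesssim R^{-2}\|\omega\|_{L^2(Q)}+R\|f\|_{L^\infty}.
\]
Where $d<4\ell_0$, this and \eqref{eq:bdry} yield $|\omega|\lesssim N_1d^{\alpha-1}$. Where $d\ge4\ell_0$, we get $|\omega|\lesssim\varepsilon\ell_0^{-2}+\ell_0\lesssim N_1\ell_0^{\alpha-1}$. Squaring the displayed bound and integrating in $x$ shows in addition that the $L^2$ norm of $\omega(t)$ on this second region is $O(\varepsilon/\ell_0+\ell_0)=O(N_1\ell_0^\alpha)$.

It follows that $\|\omega(t)\|_{B_r(x)}\lesssim N_1r^\alpha$ for $r\le d(x)/2$. Since $\Delta u=\nabla^\perp\omega$, comparison with harmonic functions gives
\[
\|\nabla u\|_{B_r(x)}\lesssim(r/r')\|\nabla u\|_{B_{r'}(x)}+N_1(r')^\alpha\qquad(r\le r'\le d(x)/2).
\]
Campanato's lemma, started from \eqref{eq:bdry}, yields $\|\nabla u\|_{B_r(x)}\lesssim N_1r^\alpha$ for $r\le d(x)/2$. Larger discs are covered by \eqref{eq:bdry}. Thus $N\lesssim N_1$.
\end{proof}

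\section{Ancient Stokes flows}

\subsection{The nonlinear problem}

We identify $\R^2$ with $\mathbb{C}$ and write $\mathbb{B}$ for the unit disc. The facts about conformal maps used below are in \cite{Po}.

\begin{theorem}\label{thm:liouville}
Let $\Om(t)$, $t\le0$, be unbounded $K$-domains that vary continuously in $C^1_{loc}$, with $0\in\Sigma(t)$. Let $u$ be measurable and divergence-free in $\Om(t)$, with $u(0,t)=0$. Suppose that $[\tau]_\alpha+\langle u\rangle_\alpha$ is bounded in time, that $\pa_t\one_\Om+\dive(\one_\Om u)=0$, and that for a.e.\ $t$
\begin{equation}\label{eq:stokes}
\int_{\Om(t)}\D u:\D\psi+\int_{\Sigma(t)}\tau\cdot\pa_\Sigma\psi=0\qquad\text{for all }\psi\in C_c^\infty(\R^2),\ \dive\psi=0.
\end{equation}
Then $\Om(0)$ is a half-plane.
\end{theorem}

\begin{proof}
In the first two steps $t$ is fixed, and the resulting bounds are uniform in $t$.

Step 1 -- The holomorphic field.

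By \eqref{eq:stokes}, \eqref{eq:tension} and de Rham's theorem, there is $p\in L^2_{loc}(\R^2)$ such that
\[
\one_\Om\D u-pI+\tau\otimes\tau\,\mathcal{H}^1|_\Sigma
\]
is divergence-free. Write this matrix as $-\cof\nabla^2A$. The exterior is connected, so we can normalize $p$ and $A$ to vanish there. The absolutely continuous and singular parts of the identity give
\begin{equation}\label{eq:A}
\D u=\nabla^2A-\tfrac12\Delta A\,I,\quad\Delta A=2p\quad\text{in }\Om,\qquad A=0,\quad\nabla A=\nu\quad\text{on }\Sigma,
\end{equation}
where traces are taken from inside. As $p$ is harmonic in $\Om$, $A$ is biharmonic there. The proof of \eqref{eq:pressure}, with \eqref{eq:tension}, gives $\|\nabla^2A\|_{\Om_r}\lesssim r^\alpha$ for all discs centered on $\Sigma$. Interior estimates yield $|\nabla^2A|\lesssim d^{\alpha-1}$, and so $\nabla A$ is uniformly $\alpha$-H\"older on $\overline\Om$. The first equation in \eqref{eq:A} is the Cauchy--Riemann system for
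\[
w=u-\nabla A.
\]
Thus $w$ is holomorphic in $\Om$ and uniformly $\alpha$-H\"older, and $u=w+\nu$ on $\Sigma$.

Step 2 -- Logarithmic growth.

We claim that $|A|\le2d$. First let $O$ be a smooth, bounded, simply connected domain, and let $A_O$ be biharmonic in $O$ with $A_O=0$ and $\pa_\nu A_O=1$ on $\pa O$. Miranda's function $P=|\nabla A_O|^2-A_O\Delta A_O$ satisfies
\[
\Delta P=2|\nabla^2A_O|^2-(\Delta A_O)^2\ge0,\qquad P|_{\pa O}=1.
\]
Hence $P\le1$, which means that $\Delta\log|A_O|\ge-A_O^{-2}$ where $A_O\ne0$. Given a conformal map $\Phi:\mathbb{B}\to O$, define $\varrho_O(\Phi(\xi))=\frac12(1-|\xi|^2)|\Phi'(\xi)|$. Then $\Delta\log\varrho_O=-\varrho_O^{-2}$, and $|A_O|/\varrho_O\to1$ at $\pa O$. The function $\log(|A_O|/\varrho_O)$ is strictly subharmonic where it is positive, so it has no positive maximum. With Koebe's theorem this gives $|A_O|\le\varrho_O\le2\dist(\cdot,\pa O)$.

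Now let $\Phi:\mathbb{B}\to\Om$ be conformal with $\Phi(1)=\infty$, and let $O_j=\Phi((1-1/j)\mathbb{B})$. By the Kellogg--Warschawski theorem, $\Phi$ is locally $C^{1,\alpha}$ on $\overline{\mathbb{B}}\setminus\{1\}$ with $\Phi'\neq0$. So on bounded sets $|\nabla^2\varrho_{O_j}|\lesssim\dist(\cdot,\pa O_j)^{\alpha-1}$, and this is bounded in $L^2$ uniformly in $j$. The functions $\one_{O_j}(A_{O_j}+\varrho_{O_j})$ belong to $H^2(\R^2)$ and are locally uniformly bounded. By Caccioppoli's inequality they are bounded in $H^2_{loc}$. A subsequence converges weakly to $\one_\Om(A_\infty+\varrho_\Om)$, where $A_\infty$ is biharmonic and $|A_\infty|\le2d$.

By \eqref{eq:A}, $\one_\Om(A+\varrho_\Om)$ is also in $H^2_{loc}(\R^2)$. Hence Lemma \ref{lem:airy} applies to $Z=\one_\Om(A-A_\infty)$. Since $|Z|\lesssim1+|x|^{1+\alpha}$, Caccioppoli's inequality gives $\|\nabla^2Z\|_{B_R}\lesssim R^\alpha$ for $R\ge1$. As $\alpha<\lambda_1$, letting $R\to\infty$ in the lemma shows that $Z=0$. This proves the claim.

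Interior estimates now give $|\nabla^jA|\lesssim d^{1-j}$. Since $\operatorname{Re}w'=-\frac12\Delta A$, we have $|w''|\lesssim d^{-2}$. We also know that $|w'|\lesssim d^{\alpha-1}$. Integrating $w''$ from infinity along the vertical rays of a bi-Lipschitz chart, we get $|w'|\lesssim\min\{d^{\alpha-1},d^{-1}\}$. A second integration in the chart yields
\begin{equation}\label{eq:log}
|w(z,t)|+|u(z,t)|\lesssim\log(2+|z|).
\end{equation}

Step 3 -- The flow of $w$.

The field $w$ is measurable in $t$ and holomorphic in $z$, so $\dot z=w(z,t)$ is locally uniquely solvable in the fluid. Along a solution let $d(t)=\dist(z(t),\Sigma(t))$, and let $y$ be a nearest point of $\Sigma(t)$. In local graph coordinates the transport equation reads $\pa_th=u_2-u_1\pa_1h$. At a Lebesgue time of the right side, follow $\Sigma$ backward in time along the normal line at $y$. This gives
\[
\dot d\ge(u(y)-w(z))\cdot\nu(y)\ge1-Cd^\alpha\qquad\text{for a.e. }t.
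\]
So forward solutions never reach the surface, and by \eqref{eq:log} they exist up to time $0$. They define injective holomorphic maps $X_{s,t}:\Om(s)\to\Om(t)$ for $s\le t\le0$, and there is $s_0>0$ such that
\begin{equation}\label{eq:inward}
\dist(X_{s,t}(z),\Sigma(t))\ge(t-s)/2\qquad\text{if }t-s\le s_0.
\end{equation}

Fix $a\notin\overline{\Om(0)}$ and let $k(z,t)=(X_{t,0}(z)-a)^{-3}$. This function is holomorphic in $z$ and solves $\pa_tk+w\cdot\nabla k=0$. On bounded time intervals, \eqref{eq:log} gives $|k|\lesssim(1+|z|)^{-3}$, and conformal invariance of the Dirichlet integral gives $\|\nabla k\|_{\Om(t)\setminus B_R}\lesssim(1+R)^{-3}$ for $R\ge0$. These bounds justify the computation
\[
\frac d{dt}\int_{\Om(t)}k=\int_{\Om(t)}(\pa_tk+u\cdot\nabla k)=\int_{\Om(t)}\nabla A\cdot\nabla k=0,
\]
in which we used that $k$ is harmonic and $A=0$ on $\Sigma$. Therefore, for every $L>0$,
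\begin{equation}\label{eq:moment}
\int_{\Om(0)}(z-a)^{-3}=\int_{\Om(-L)}(X_{-L,0}(z)-a)^{-3},
\end{equation}
both integrals being taken with respect to area.

Step 4 -- The past is swept to infinity.

Let $L$ be large and $R=L\log^2L$. By \eqref{eq:log}, during $[-L,0]$ the trajectories of $w$ and the surface move by $o(R)$ inside $B_{4R}$. Moreover $|X_{-L,0}(z)|\ge|z|/2$ when $|z|\ge R$. We claim that
\begin{equation}\label{eq:sweep}
|X_{-L,0}(z)|\gtrsim R(\log L)^{-C}\qquad\text{for }z\in\Om(-L)\cap B_R.
\end{equation}

Let $z(t)=X_{-L,t}(z)$. Choose a second trajectory $z_*(t)$ starting in $B_R$ at distance $\gtrsim R$ from $\Sigma(-L)$. It stays in $B_{2R}$ and at distance $\gtrsim R$ from the surface. Let $\Phi_t:\mathbb{B}\to\Om(t)$ be conformal with $\Phi_t(0)=z_*(t)$, and set
\[
\xi(t)=\Phi_t^{-1}(z(t)),\qquad G(t)=-\log|\xi(t)|.
\]
Thus $G(t)$ is the Green function of $\Om(t)$ at the pair $z(t),z_*(t)$.

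For $0<t-s\le s_0$, the map $\phi=\Phi_t^{-1}\circ X_{s,t}\circ\Phi_s$ sends $\mathbb{B}$ into itself and fixes $0$. By \eqref{eq:inward} and Koebe's theorem,
\[
(t-s)/2\le(1-|\phi|^2)|\Phi_t'\circ\phi|\le2|\Phi_t'\circ\phi|\log(1/|\phi|).
\]
Consequently the subharmonic function
\[
\log\Big|\frac{\phi(\xi)}\xi\Big|+\frac{t-s}{4|\Phi_t'(\phi(\xi))|}
\]
is at most $-\log|\xi|$. By the maximum principle it is nonpositive. At $\xi=\xi(s)$ this says that
\begin{equation}\label{eq:schwarz}
G(t)\ge G(s)+\frac{t-s}{4|\Phi_t'(\xi(t))|}.
\end{equation}

In particular $G$ increases. Suppose that $G(0)\le1$. In a bi-Lipschitz chart, $z(t)$ is joined to $z_*(t)$ by a Harnack chain of length $O(\log(2+R/d(t)))$. Hence $d(t)\lesssim RG(t)^\theta$ for some fixed $\theta\in(0,1)$. Koebe's theorem gives $|\Phi_t'(\xi(t))|\lesssim d(t)/G(t)\lesssim RG(t)^{\theta-1}$. By concavity and \eqref{eq:schwarz},
\[
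G(t)^\theta-G(s)^\theta\ge\theta G(t)^{\theta-1}(G(t)-G(s))\gtrsim(t-s)/R.
\]
Summing over a partition of $[-L,0]$ yields $G(0)^\theta\gtrsim L/R=(\log L)^{-2}$. This bound also holds, trivially, if $G(0)>1$. In either case the distortion theorem gives $|z(0)|\ge d(0)\gtrsim R\min\{1,G(0)\}^2$, and \eqref{eq:sweep} follows.

The right side of \eqref{eq:moment} is therefore $O(R^{-1}(\log L)^{3C})$. Letting $L\to\infty$, we obtain
\begin{equation}\label{eq:null}
\int_{\Om(0)}(z-a)^{-3}=0\qquad\text{for all }a\notin\overline{\Om(0)}.
\end{equation}

Step 5 -- Conclusion.

What remains is a special case of Sakai's theorem \cite{Sa}, for which we include a proof. Write $\Om=\Om(0)$, fix $a_0\notin\overline\Om$, and define the area integral
\[
Y(a)=-\frac1\pi\int_\Om\Big(\frac1{z-a}-\frac1{z-a_0}-\frac{a-a_0}{(z-a_0)^2}\Big).
\]
The function $Y$ is continuous, grows at most polynomially, and satisfies $\bar\pa Y=\one_\Om$. Outside $\overline\Om$ we have $Y''=0$ by \eqref{eq:null}, and $Y(a_0)=Y'(a_0)=0$. So $Y$ vanishes there. Hence $\mathcal{S}(z)=\bar z-Y(z)$ is holomorphic in $\Om$ and equals $\bar z$ on $\Sigma$.

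Let $\Phi$ map the upper half-plane conformally onto $\Om$, fixing infinity. It grows at most polynomially, because it extends to a quasiconformal map of the plane. The formula $\Phi(\xi)=\overline{\mathcal{S}(\Phi(\bar\xi))}$ continues it to an entire function of polynomial growth. Thus $\Phi$ is a polynomial. Being injective on a half-plane, it has degree at most two. If the degree were two, the part of $\pa B_R$ outside $\Om$ would have angle tending to zero as $R\to\infty$, contrary to Lemma \ref{lem:geom}(1). So $\Phi$ is affine.
\end{proof}

\subsection{The linearized problem}

Let $\Pi=\{x_2<0\}$.

\begin{lemma}\label{lem:linear}
For $t\le0$, let $v(\cdot,t)$ be divergence-free in $\Pi$ with $v(0,t)=0$, and let $h(x_1,t)$ be continuous. Suppose that $\langle v\rangle_\alpha$ and the $\alpha$-H\"older seminorm of $\pa_1h$ are bounded in time, that $\pa_th=v_2$ on $\pa\Pi$, and that for a.e.\ $t$
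\[
\int_\Pi\D v:\D\psi+\int_{\pa\Pi}\pa_1h\,\pa_1\psi_2=0\qquad\text{for all }\psi\in C_c^\infty(\R^2),\ \dive\psi=0.
\]
Then $h(\cdot,0)$ is affine.
\end{lemma}

\begin{proof}
Convolve in $x_1$ with a Schwartz function whose Fourier transform has compact support in $\R\setminus\{0\}$. The resulting pair $(v^\sharp,h^\sharp)$ is bounded, uniformly in $t$. It solves the stationary Stokes equations with $S(v^\sharp,p)e_2=\pa_1^2h^\sharp e_2$ on $\pa\Pi$. At frequency $k$, boundedness forces the stream function to be $(c_1+c_2x_2)e^{|k|x_2}$. The tangential condition gives $c_2=-|k|c_1$, and the normal condition then gives $\hat v_2^\sharp=-|k|\hat h^\sharp$ on $\pa\Pi$. So $h^\sharp(0)=e^{-L|\pa_1|}h^\sharp(-L)$, which tends to zero as $L\to\infty$. The Fourier transform of $h(\cdot,0)$ is thus supported at the origin. A polynomial whose derivative has finite $\alpha$-H\"older seminorm is affine.
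\end{proof}

\section{Regularity for the full nonlinear equation}

\subsection{H\"older estimates}

\begin{theorem}\label{thm:holder}
Let $0<T\le\infty$ and assume \eqref{eq:hyp}. Then $M$ and $N$ are bounded on $[0,T)$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:velocity} it suffices to bound $M$. Suppose that it is unbounded.

Step 1 -- Rescaling.

Choose $t_k\ge t_*$ such that $M_k=[\tau(t_k)]_\alpha\to\infty$ and $M(t_k)\le2M_k$. Choose $x_k,y_k\in\Sigma(t_k)$, at distance $r_k$ along the surface, with
\begin{equation}\label{eq:nontrivial}
|\tau(x_k)-\tau(y_k)|\ge\delta_k/2,\qquad\delta_k:=M_kr_k^\alpha.
\end{equation}
Then $\delta_k\le4$ and $r_k\to0$. Let $x_k(t)\in\Sigma(t)$ be the particle path through $x_k$ at time $t_k$. For $t\le0$ write $t'=t_k+r_kt$ and define
\[
\Om_k(t)=r_k^{-1}\big(\Om(t')-x_k(t')\big),\qquad u_k(x,t)=u(x_k(t')+r_kx,t')-u(x_k(t'),t').
\]
The time intervals on which these are defined exhaust $(-\infty,0]$. We have $0\in\Sigma_k(t)$ and, by Theorem \ref{thm:velocity},
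\begin{equation}\label{eq:rescaled}
[\tau_k]_\alpha+\langle u_k\rangle_\alpha\lesssim\delta_k,\qquad|u_k(x,t)|\lesssim\delta_k|x|^\alpha.
\end{equation}
The domain $\Om_k$ is transported by $u_k$.

Let $\psi\in C_c^\infty(\R^2\times(-\infty,0))$ be divergence-free. In the new variables, \eqref{eq:weak} becomes
\[
\iint_{\Om_k}\D u_k:\D\psi+\iint_{\Sigma_k}\tau_k\cdot\pa_\Sigma\psi=\iint_{\Om_k}\big(r_ku\cdot(\pa_t\psi+u_k\cdot\nabla\psi)+r_k^2f\cdot\psi\big),
\]
where $u$ and $f$ are evaluated at the original point. By \eqref{eq:U}, $r_k|u|\lesssim\delta_kr_k^{1-\alpha}M_k^{-\alpha/(1+\alpha)}$. Hence
\begin{equation}\label{eq:approx}
\iint_{\Om_k}\D u_k:\D\psi+\iint_{\Sigma_k}\tau_k\cdot\pa_\Sigma\psi=o(\delta_k).
\end{equation}
We pass to a subsequence along which $\delta_k\to\delta$.

Step 2 -- The case $\delta>0$.

By \eqref{eq:K}, the length of the component of $\Sigma_k(t)$ through the origin tends to infinity, and the other components leave every compact set. Parametrize that component by arclength from the origin, with the fluid on the left. By \eqref{eq:rescaled} and the arc-chord bound, these parametrizations are precompact in $C^1_{loc}$, and each limit bounds an unbounded $K$-domain. The functions $\one_{\Om_k(t)}$ are uniformly Lipschitz in $t$ with values in $L^1_{loc}$, and a limit parametrization is determined by its domain. So a subsequence converges in $C^1_{loc}$, locally uniformly in $t$, to a continuous family $\Om_\infty(t)$.

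Along a further subsequence, $\one_{\Om_k}u_k$ and $\one_{\Om_k}\nabla u_k$ converge weakly in $L^2_{loc}$. The bounds \eqref{eq:rescaled}, the transport equation and \eqref{eq:approx} pass to the limit, which therefore satisfies the hypotheses of Theorem \ref{thm:liouville}. Thus $\Om_\infty(0)$ is a half-plane. But by \eqref{eq:nontrivial} two of its tangents differ by at least $\delta/2$, a contradiction.

Step 3 -- The case $\delta=0$.

Apply an isometry so that the tangent half-plane of $\Om_k(0)$ at the origin is $\Pi$, and orient the surface so that $\tau_k=e_1$ there. By \eqref{eq:rescaled}, on each compact set of space-time the surface stays within $O(\delta_k)$ of $\pa\Pi$. Since $[\tau_k]_\alpha\lesssim\delta_k$, it is there a graph $x_2=\delta_kh_k(x_1,t)$, with $h_k$ bounded in $C^{1,\alpha}$ in space and Lipschitz in time. Moreover,
\[
\tau_k=e_1+\delta_k\pa_1h_k\,e_2+O(\delta_k^2),\qquad\pa_th_k=\delta_k^{-1}u_k\cdot e_2+O(\delta_k).
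\]
Along a subsequence, $h_k\to h$ and $\pa_1h_k\to\pa_1h$ locally uniformly, and $u_k/\delta_k\rightharpoonup v$ together with its gradient. The traces converge weakly too, since $u_k/\delta_k$ is uniformly H\"older in space. The constant $e_1$ does not contribute to the surface integral in \eqref{eq:approx}. Dividing that identity by $\delta_k$, we see that $(v,h)$ satisfies the hypotheses of Lemma \ref{lem:linear}. So $\pa_1h(\cdot,0)$ is constant, which again contradicts \eqref{eq:nontrivial}.
\end{proof}

\subsection{Higher regularity}

The bounds of Theorem \ref{thm:holder} are subcritical, and we can recover the strong class by freezing coefficients. We use the maximal regularity theorem of Shibata and Shimizu for the half-space \cite{SS}; see also \cite{Sh}. Norms are taken over a time interval $(t_0,t_1)$ of length at most $1$. We write $W^{2,1}_q=L^q_tW^{2,q}(\Pi)\cap W^{1,q}_tL^q(\Pi)$ and $\mathcal{Y}=L^q_tW^{1,q}(\Pi)\cap H^{1/2,q}_tL^q(\Pi)$. To compute the latter norm we reflect evenly at $t_1$ and extend by zero. For functions that vanish near $t_0$ we have $\|\nabla v\|_{\mathcal{Y}}\le C_q\|v\|_{W^{2,1}_q}$.

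\begin{lemma}[\cite{SS,Sh}]\label{lem:maxreg}
Let $(v,\pi,\eta)$ have bounded support and vanish near $t=t_0$, and suppose that
\[
\cN:=\|v\|_{W^{2,1}_q}+\|\nabla\pi\|_{L^q}+\|\eta\|_{L^qW^{3-1/q,q}}+\|\pa_t\eta\|_{L^qW^{2-1/q,q}}<\infty.
\]
If
\[
\left\{
\begin{aligned}
&\pa_tv-\dive S(v,\pi)=F^1,\qquad\dive v=F^2=\dive\tilde F^2&&\text{in }\Pi,\\
&S(v,\pi)e_2-\pa_1^2\eta\,e_2=(F^3,F^4),\qquad\pa_t\eta-v_2=F^5&&\text{on }\pa\Pi,
\end{aligned}
\right.
\]
then
\[
\cN\le C_q\big(\|(F^1,\pa_t\tilde F^2)\|_{L^q}+\|(F^2,F^3)\|_{\mathcal{Y}}+\|F^4\|_{L^qW^{1-1/q,q}}+\|F^5\|_{L^qW^{2-1/q,q}}\big).
\]
\end{lemma}

In the references $F^4$ is measured in $\mathcal{Y}$ as well. The version above follows by adding an extension of $F^4$ to $\pi$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Step 1 -- The limit at time $T$.

By Theorem \ref{thm:holder}, the surface is bounded in $C^{1,\alpha}$ and $u$ is bounded in $C^\alpha\cap H^1$. Since the surface moves with bounded speed, it converges in $C^1$ to the boundary of a bounded $K$-domain $\Om(T)$. The family $\{\Om(t)\}_{t\le T}$ is compact in $C^1$.

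The velocity converges uniformly as well. Indeed, the difference of two uniform limit points belongs to the space $V$ of $\Om(T)$. By \eqref{eq:weak} it is orthogonal in $L^2$ to every smooth divergence-free field defined near $\overline{\Om(T)}$. Such fields are dense in $V$, by Lemma \ref{lem:geom}(5) and mollification.

Step 2 -- Terms of lower order.

For $t_1<T$ put
\[
e(t)=1+\|u\|_{W^{2,q}}+\|\pa_tu\|_{L^q}+\|p\|_{W^{1,q}},\qquad\cE=1+\|e\|_{L^q(0,t_1)}.
\]
We call a quantity \emph{negligible} if for each $\epsilon>0$ it is at most $\epsilon\cE+C_\epsilon$, with $C_\epsilon$ independent of $t_1$. Let $\beta=\min\{\alpha,1-2/q\}>1/2$. By Sobolev embedding and the stress condition, $\nabla u$ and the curvature have $C^\beta$ norms $O(e)$. Interpolation with Theorem \ref{thm:holder} gives
\begin{equation}\label{eq:theta}
\|\nabla u\|_{L^\infty}+\|\pa_\Sigma\tau\|_{L^\infty}+\|p\|_{L^\infty(\Sigma)}\lesssim e^\theta,\qquad\theta=\frac{1-\alpha}{1-\alpha+\beta}<\frac12.
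\end{equation}
A harmonic function with zero trace vanishes. So a compactness argument gives, uniformly in $t$,
\[
\|p\|_{L^q}\le\epsilon\|\nabla p\|_{L^q}+C_\epsilon\big(\|p\|_{L^\infty(\Sigma)}+\|\Delta p\|_{W^{-2,q}}\big).
\]
Here $\Delta p=\dive f-\dive\dive(u\otimes u)$ is bounded in $W^{-2,q}$. Hence the space-time $L^q$ norm of $p$ is negligible.

In a coordinate box write $u=\nabla^\perp\Psi$, where $\Psi$ has mean zero on a fixed disc inside the fluid. Compactness gives, in the same way,
\[
\|\pa_t\Psi\|_{L^q}\le\epsilon\|\pa_tu\|_{L^q}+C_\epsilon\|\pa_tu\|_{W^{-1,q}}.
\]
By the momentum equation the last norm is $O(e^\theta+\|p\|_{L^q})$. So the space-time $L^q$ norm of $\pa_t\Psi$ is negligible too.

Step 3 -- Localization.

Fix $x_0\in\Sigma(T)$ and $\delta>0$. Rotate the coordinates and pass to the Galilean frame with velocity $u(x_0,T)$. By Step 1 there are a box around $x_0$ and a time $t_0<T$ such that, in the box and for $t_0\le t<T$, the fluid is $\{x_2<h(x_1,t)\}$ and $|\pa_1h|+|u|\le\delta$. From $\pa_th=u_2-u_1\pa_1h$ and \eqref{eq:theta} we get $|\pa_1^2h|+|\pa_t\pa_1h|\lesssim e^\theta$.

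Let $\chi$ be a cutoff in the box that vanishes near $t_0$, equals $1$ near $(x_0,T)$, and equals a function $\chi_0(x_1,t)$ near the surface. Define
\[
(v,\pi)(x,t)=\big(\nabla^\perp(\chi\Psi),\,\chi p\big)(x_1,x_2+h(x_1,t),t),\qquad\eta=\chi_0h.
\]
Then $|\nabla v|+|\pa_1^2\eta|\lesssim e^\theta$. A direct computation shows that these functions solve the system of Lemma \ref{lem:maxreg} with
\begin{align*}
F^1&=a\nabla^2v+a\nabla\pi+O(|\pa_t\Psi|+|p|+e^{2\theta}),&F^2&=\pa_1h\,\pa_2v_1,\qquad\tilde F^2=\pa_1h\,v_1e_2,\\
F^3&=a\nabla v+R^3,&F^4&=a\nabla v+a\,\pa_1^2\eta+R^4,\\
F^5&=O(1),&\pa_1F^5&=-\pa_1h\,\pa_1v_1-u_1\pa_1^2\eta+R^5.
\end{align*}
Here $a$ stands for various smooth functions of $\pa_1h$ that vanish at zero, so that $|a|\le C\delta$ with an absolute constant. The $R^i$ are smooth functions of $(x,t,h,\pa_1h,u,\Psi)$, and all terms have bounded support. The formulas for $F^3$ and $F^4$ come from the components of the stress condition along $\tau$ and $\nu$. For this reason no curvature appears in $F^3$.

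The spatial Lipschitz norms of $a$, $u$ and $R^i$ are $O(e^\theta)$. Interpolation in time gives $\|R^3\|_{\mathcal{Y}}\lesssim\cE^{1/2}$. For the products we use
\begin{align*}
\|ay\|_{W^{1-1/q,q}}&\le C_q\|a\|_{L^\infty}\|y\|_{W^{1-1/q,q}}+C\|a\|_{W^{1,\infty}}\|y\|_{L^q},\\
\|ay\|_{\mathcal{Y}}&\le C_q\|a\|_{L^\infty}\|y\|_{\mathcal{Y}}+C\|y\,\pa_1a\|_{L^q}+C\|a\|_{C^{3/4}_tL^\infty_x}\|y\|_{L^q},
\end{align*}
the first also with $u_1$ in place of $a$. The second holds because the commutator of $|\pa_t|^{1/2}$ with $a$ has an integrable kernel. As $q>4$ and $|\pa_ta|\lesssim e^\theta$, we have $\|a\|_{C^{3/4}_tL^\infty_x}\lesssim\cE^\theta$. For $y=\nabla v$ or $y=\pa_1^2\eta$, the terms after the first on each right side thus contribute $O(\cE^{2\theta})$, which is negligible. Lemma \ref{lem:maxreg} on $(t_0,t_1)$ now gives
\[
\cN\le C_q\delta\cN+\text{negligible terms}.
\]
We fix $\delta$ in terms of $q$ alone and conclude that $\cN$ is negligible. Near a point of $\Om(T)$ the same argument applies, without the change of variables and with $\eta=0$.

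Step 4 -- Conclusion.

For some $T'<T$, finitely many of the regions $\{\chi=1\}$ cover the fluid during $[T',T)$. Undoing the changes of variables costs only negligible terms, and $e\in L^q(0,T')$. So $\cE$ itself is negligible, and hence bounded as $t_1\to T$. The norms $\cN$ are then bounded too, which gives the required regularity of the functions $h$. The solution is strong on $[0,T]$.
\end{proof}

\subsection{The vessel}

\begin{proof}[Proof of Theorem \ref{thm:vessel}]
Reflect the solution across the bottom and the side walls, taking the normal velocity odd and the other unknowns even. By \eqref{eq:walls} we obtain a strong solution of \eqref{eq:ns} on the cylinder $(\R/2W\mathbb{Z})\times\R$, with $\Om(t)=\{|x_2|<\zeta\}$ and $f=-g\nabla|x_2|$. The bounds on $\pa_1\zeta$ and $1/\zeta$ give a bound on $\cK$. If $T<\infty$, Theorem \ref{thm:main} applies.

Let $T=\infty$. By \eqref{eq:energy}, the energy $\int_{\Om}(\frac12|u|^2+g|x_2|)+|\Sigma|$ decreases at the rate $\|\D u\|^2$. So \eqref{eq:hyp} holds, and Theorem \ref{thm:holder} bounds $\zeta$ in $C^{1,\alpha}$ and $u$ in $C^\alpha$ for all time. The only periodic rigid motions are translations, and $u$ has mean zero by symmetry. Korn's inequality therefore gives $\int_0^\infty\|u\|_{H^1}^2<\infty$.

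Given $t_k\to\infty$, a subsequence of $\zeta(\cdot,t_k+\cdot)$ converges in $C([0,1];C^1)$. The limit $\zeta_\infty$ is independent of time and satisfies \eqref{eq:weak} with $u=0$. For smooth periodic $\phi(x_1)$ of mean zero, choose a divergence-free test field that equals $\phi e_2$ near the upper surface and vanishes for $x_2\le0$. This gives
\[
\int\Big(\frac{\pa_1\zeta_\infty\,\pa_1\phi}{\sqrt{1+|\pa_1\zeta_\infty|^2}}+g\zeta_\infty\phi\Big)dx_1=0.
\]
By density we may take for $\phi$ the difference between $\zeta_\infty$ and its mean. Hence $\zeta_\infty$ is constant, and conservation of area determines its value. Thus $\zeta(\cdot,t)$ converges to its mean in $C^1$. Since the total energy is monotone, $\|u(t)\|^2$ has a limit, which is zero because this function is integrable. The $C^\alpha$ bound makes the convergence of $u$ uniform.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADM} G. Acosta, R. G. Dur\'an, M. A. Muschietti, Solutions of the divergence operator on John domains, \emph{Adv. Math.} 206 (2006).

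\bibitem{Be} J. T. Beale, Large-time regularity of viscous surface waves, \emph{Arch. Rational Mech. Anal.} 84 (1984).

\bibitem{CCFGG} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo, J. G\'omez-Serrano, Splash singularities for the free boundary Navier--Stokes equations, \emph{Ann. PDE} 5 (2019).

\bibitem{CS} D. Coutand, S. Shkoller, On the splash singularity for the free-surface of a Navier--Stokes fluid, \emph{Ann. Inst. H. Poincar\'e C} 36 (2019).

\bibitem{CHK} L. J. Cummings, S. D. Howison, J. R. King, Conserved quantities in Stokes flow with free surfaces, \emph{Phys. Fluids} 9 (1997).

\bibitem{Gi} M. Giaquinta, \emph{Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems}, Princeton University Press, 1983.

\bibitem{GG} Y. Giga, Z. Gu, On existence of a collapsed bubble with surface tension in viscous incompressible fluid, arXiv:2606.31266.

\bibitem{GKLMS} M. V. Gnann, H. Kn\"upfer, K. M. Lam, N. Masmoudi, J. Sauer, Stokes flow in a wedge with a moving contact point: well-posedness with a fixed contact angle and Navier slip, arXiv:2611.22008.

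\bibitem{GT} Y. Guo, I. Tice, Stability of contact lines in fluids: 2D Stokes flow, \emph{Arch. Ration. Mech. Anal.} 227 (2018).

\bibitem{GTWYZ} Y. Guo, I. Tice, L. Wu, X. Yang, Y. Zheng, Global well-posedness of contact lines: 2D Navier--Stokes flow, arXiv:2407.17895.

\bibitem{GTY} Y. Guo, I. Tice, X. Yang, Asymptotic stability of capillary surfaces in three dimensions, arXiv:2611.40143.

\bibitem{HLY} C. Hao, T. Luo, S. Yang, Classification of finite-time blow-up mechanisms for the incompressible free-boundary Euler equations with surface tension, arXiv:2507.10032.

\bibitem{Ho} R. W. Hopper, Plane Stokes flow driven by capillarity on a free surface, \emph{J. Fluid Mech.} 213 (1990).

\bibitem{Jo} P. W. Jones, Quasiconformal mappings and extendability of functions in Sobolev spaces, \emph{Acta Math.} 147 (1981).

\bibitem{KPW} M. K\"ohne, J. Pr\"uss, M. Wilke, Qualitative behaviour of solutions for the two-phase Navier--Stokes equations with surface tension, \emph{Math. Ann.} 356 (2013).

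\bibitem{KO} V. A. Kondratiev, O. A. Oleinik, Boundary-value problems for partial differential equations in non-smooth domains, \emph{Russian Math. Surveys} 38 (1983).

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva, \emph{Linear and Quasi-linear Equations of Parabolic Type}, American Mathematical Society, 1968.

\bibitem{Mi} C. Miranda, Formule di maggiorazione e teorema di esistenza per le funzioni biarmoniche di due variabili, \emph{Giorn. Mat. Battaglini} 78 (1948).

\bibitem{Po} Ch. Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer, 1992.

\bibitem{Ri} S. Richardson, Two-dimensional slow viscous flows with time-dependent free boundaries driven by surface tension, \emph{European J. Appl. Math.} 3 (1992).

\bibitem{Sa} M. Sakai, Null quadrature domains, \emph{J. Analyse Math.} 40 (1981).

\bibitem{Sc} B. Schweizer, A well-posed model for dynamic contact angles, \emph{Nonlinear Anal.} 43 (2001).

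\bibitem{Sh} Y. Shibata, $\mathcal{R}$ boundedness, maximal regularity and free boundary problems for the Navier Stokes equations, in \emph{Mathematical Analysis of the Navier--Stokes Equations}, Lecture Notes in Math. 2254, Springer, 2020; arXiv:1905.12900.

\bibitem{SS} Y. Shibata, S. Shimizu, On the maximal $L_p$-$L_q$ regularity of the Stokes problem with first order boundary condition; model problems, \emph{J. Math. Soc. Japan} 64 (2012).

\bibitem{Si} L. Simon, Schauder estimates by scaling, \emph{Calc. Var. Partial Differential Equations} 5 (1997).

\bibitem{So} V. A. Solonnikov, Unsteady motion of a finite mass of fluid, bounded by a free surface, \emph{J. Soviet Math.} 40 (1988).

\bibitem{ZT} Y. Zheng, I. Tice, Local well posedness of the near-equilibrium contact line problem in 2-dimensional Stokes flow, \emph{SIAM J. Math. Anal.} 49 (2017); arXiv:1609.07085.

\end{thebibliography}

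\end{document}
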